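\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\sC}{{\mathcal C}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sJ}{{\mathcal J}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Spec}{{\rm Spec}\,}
\newcommand{\lct}{{\rm lct}}
\newcommand{\tr}{{\rm tr}\,}
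\newcommand{\hs}[1]{\langle #1\rangle}

\title[Fano manifolds of small coindex]{Fano manifolds of polynomially small coindex are weighted complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a Fano manifold of large dimension $n$ and index at least $n+1-n^{1/400}$ is a weighted complete intersection. Nothing is assumed about the fundamental linear system. This extends the classifications of Kobayashi--Ochiai, Fujita and Mukai to a range in which the coindex grows like a power of the dimension. The proof uses the base loci of fundamental forms to produce sections of the fundamental divisor, and a multiplicative property of Hilbert series to split the conormal bundle. In particular, in this range, projective spaces and hyperquadrics are the only Euler-symmetric Fano manifolds and the only equivariant compactifications of vector groups.
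\end{abstract}
\maketitle

\section{Introduction}

In \cite{FH}, Fu and Hwang showed that an Euler-symmetric projective variety can be recovered from its fundamental forms at a general point, and they related the base loci of these forms to rational curves of low degree. Their main applications concern Fano manifolds of Picard number one which compactify a vector group. Fu and Montero \cite{FM} classified those of dimension $n$ and index at least $n-2$. This is the range in which Fano manifolds themselves have been classified: the cases of coindex $c = n+1-{\rm index} \leq 3$ are due to Kobayashi--Ochiai \cite{KO}, Fujita \cite{Fj}, Mukai \cite{Mu} and Mella \cite{Me}. In dimension greater than $10$, their lists contain only weighted complete intersections.

Here we apply fundamental forms to the classification problem itself, with no group action. Our main result is that \emph{a Fano manifold of coindex $c$ and dimension $n \geq \max(c,10^4)^{400}$ is a weighted complete intersection} (Theorem \ref{t.main}). The exponent has not been optimized. What matters is that the bound is polynomial in $c$, while Grassmannians show that it must be at least linear. It follows that in this range a Fano manifold with infinite automorphism group is a projective space or a hyperquadric (Corollary \ref{c.Euler}).

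There are two difficulties. The first is that the fundamental divisor $L$ is not known to have any section. The existence of good members of $|L|$ for $c \leq 3$ is proved in \cite{Me} and \cite{Am}, and the case $c=4$ is studied in \cite{Fl} and \cite{Li}. As in these works, we lift sections from a non-klt locus. The new point is to cut this locus by sections whose fundamental forms vanish on the lines through a point. This forces its Hilbert function to grow slowly, and Markov's inequality for polynomials then gives the non-vanishing (Proposition \ref{p.ladder}).

The second difficulty is of the same nature as Hartshorne's conjecture, and it is present even when $L$ is very ample. The criteria of Barth--Van de Ven \cite{BV} and Bertram--Ein--Lazarsfeld \cite{BEL}, and the recent one in \cite{D}, require the degree to be small compared with the dimension. That of Ionescu--Russo \cite{IR} requires quadratic equations. In our range the degree $L^n$ can be $2^c$, which exceeds every power of $n$, and we have no useful bound on the codimension in advance. We show instead that normalized Hilbert series are multiplicative on tensor bundles (Proposition \ref{p.mult}). A dimension count along the diagonal then splits the conormal bundle, whatever its rank may be (Proposition \ref{p.split}). The idea of splitting the conormal bundle by vanishing theorems appears in \cite{BEL}, and \cite{D} also argues by comparing dimensions of spaces of sections.

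We work over $\C$.

\section{Fano manifolds of small coindex and fundamental forms}

\begin{definition}\label{d.coindex}
Let $X$ be a Fano manifold of dimension $n$. Its {\em index} is the largest integer $\iota$ such that $-K_X \sim \iota L$ for a divisor $L$, called the {\em fundamental divisor}. Its {\em coindex} is $c := n+1-\iota$. We write $\sO(m) := \sO_X(mL)$ and
$$R := \oplus_{m \geq 0} H^0(X, \sO(m)).$$
We say that $X$ is a {\em weighted complete intersection} if $R$ is the quotient of a positively graded polynomial ring by a homogeneous regular sequence.
\end{definition}

\begin{example}\label{e.range}
An intersection of $c$ hyperquadrics has coindex $c$ and degree $2^c$. A nonsingular hypersurface of degree $6$ in $\BP(1^n,2,3)$ has coindex $2$, and $|L|$ has a base point. The Grassmannian ${\rm Gr}(2,c+3)$ has coindex $c$ and dimension $2c+2$. For $c \geq 2$ it is not a weighted complete intersection, because $b_4=2$.
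\end{example}

The case $c=0$ is projective space \cite{KO}. Until the proof of Theorem \ref{t.main}, we fix $X$ with $c \geq 1$ and an integer $\kappa$ satisfying
\begin{equation}\label{e.kappa}
\kappa \geq \max(c,100), \qquad \kappa^{361} \leq n \leq 2^{\kappa}-2.
\end{equation}
Since $\iota > n/2+1$, we have ${\rm Pic}(X) = \Z L$ by \cite{Wi}. Slopes of sheaves are normalized so that $\sO(1)$ has slope $1$. Kodaira vanishing gives $H^q(X,\sO(m))=0$ for $0<q<n$ and all $m$, so $R$ is Cohen--Macaulay.

An irreducible rational curve of $L$-degree $1$ will be called a {\em line}. Part (ii) of the next lemma is the analogue of Proposition 4.3 (1) of \cite{FH}.

\begin{lemma}\label{l.lines}
Let $x \in X$ be any point.
\begin{itemize}
\item[(i)] There is an irreducible closed subvariety $\Lambda \subset X$ of dimension at least $n-c$ which is a union of lines through $x$.
\item[(ii)] Let $Y \subset X$ be a subvariety which is nonsingular at $x$. A section of $\sO_Y(m)$ vanishing to order $>m$ at $x$ vanishes on every line of $Y$ through $x$.
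\end{itemize}
\end{lemma}

\begin{proof}
By Mori's theorem, there is a rational curve through $x$ of anticanonical degree at most $n+1$. It is a line because $2\iota>n+1$. Its deformations through $x$ form a proper family, so they sweep out a subvariety of dimension at least $\iota-1=n-c$ (\cite{Ko}, IV.2.6). This proves (i). For (ii), pull the section back to the normalization of the line.
\end{proof}

\begin{definition}\label{d.cone}
The punctured cone $U := \Spec R \setminus \{0\}$ is a principal $\C^{\times}$-bundle over $X$. For a vector bundle $E$ on $X$, we identify $H^0(E(m))$ with the homogeneous sections of degree $m$ of the pull-back of $E$ to $U$. Let $\sP$ be the bundle on $X$ to which $\Omega_U$ descends. Thus $df \in H^0(\sP(m))$ for $f \in R_m$. Contraction with the Euler vector field gives an extension
\begin{equation}\label{e.Euler}
0 \to \Omega_X \to \sP \to \sO \to 0,
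\end{equation}
whose class is a nonzero multiple of $c_1(L)$.
\end{definition}

\begin{lemma}\label{l.slope}
Every nonzero subsheaf of $\sP^{\otimes j}$ has slope at most $-j/(c+1)$. In particular, $H^0(\sP^{\otimes j}(m))=0$ if $j>(c+1)m$.
\end{lemma}

\begin{proof}
Maximal slopes are additive under tensor products (\cite{HL}, Theorem 3.1.4), so we may assume $j=1$. Let $G \subset \sP$ be a saturated subsheaf of rank $g>0$ with $\det G = \sO(-a)$. It is a subbundle outside a subset of codimension at least two. Let $f:\BP^1 \to X$ be a nonconstant free curve, deformed so as to avoid this subset (\cite{Ko}, II.3.7).

The bundle $f^*\sP$ has no summand of positive degree. The pull-back of (\ref{e.Euler}) does not split, so $h^0(f^*\sP)=h^0(f^*\Omega_X)$. Therefore $f^*G$ has no summand of positive degree and at most $h^0(f^*\Omega_X)$ trivial summands. Hence
$$a \cdot \deg f^*L \geq g - h^0(f^*\Omega_X).$$
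Taking $f$ very free (\cite{Ko}, V.2.13), we get $a \geq 1$. There is also a curve with $f^*T_X = \sO(2) \oplus \sO(1)^p \oplus \sO^{n-1-p}$ (\cite{Ko}, IV.2.10). It is a line, so $n-1-p=c$ and $a \geq g-c$. Thus $(c+1)a \geq a+c \geq g$.
\end{proof}

\begin{definition}\label{d.FF}
Filter $R_m$ by the order of vanishing at a point $x \in X$. The leading terms of the sections of order $j$ form a subspace $F^j_x(m) \subset \Sym^j T^*_xX$, the $j$-th {\em fundamental form} of $|mL|$ at $x$. When $mL$ is very ample, this is Definition 2.4 of \cite{FH}.
\end{definition}

The next proof adapts the jet filtration argument of Lyu and Zhang \cite{LZ} (see also \cite{Ra}) to a tangent bundle which need not be semistable.

\begin{proposition}\label{p.growth}
The Hilbert series of $R$ has the form
$$H(t) = \frac{h(t)}{(1-t)^{n+1}}, \qquad h(t)=\sum_{j=0}^{c} h_jt^j, \qquad \sum_j |h_j| \leq 2^{2\kappa^3}.$$
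\end{proposition}

\begin{proof}
We have $h^0(\sO(m))=\chi(\sO(m))$ for $m \geq c-n$. Taking $(n+1)$-st differences shows that $h$ is a polynomial of degree at most $c$.

Fix $m \geq 0$ and put $f_j := \dim F^j_x(m)$ for a general point $x$. The kernels of the jet maps give a finite filtration of the trivial bundle $R_m \otimes \sO$. Its $j$-th graded piece is a subsheaf of rank $f_j$ of $(\Sym^j\Omega_X)(m) \subset \sP^{\otimes j}(m)$. The degrees of these pieces add up to zero. Writing $T:=(c+1)m$, we obtain $\sum_j (T-j)f_j \geq 0$ from Lemma \ref{l.slope}. Consequently
$$\dim R_m \leq \sum_{j \leq T}(T+1-j)\binom{n+j-1}{j} = \binom{n+1+T}{T} \leq (n+2)^{(c+1)m}.$$
From $h=(1-t)^{n+1}H$ we get $\sum_j |h_j| \leq (c+1)^2(n+2)^{c(c+1)}$, which is at most $2^{2\kappa^3}$ by (\ref{e.kappa}).
\end{proof}

\section{Base loci of the fundamental linear system}

Markov's inequality says that a real polynomial $P$ of degree at most $\delta$ satisfies $\sup |P'| \leq (2\delta^2/b) \sup|P|$ on $[0,b]$. Every point of this interval is within $1/2$ of an integer. So if $b \geq 2\delta^2$ is an integer, then
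\begin{equation}\label{e.EZ}
\sup_{[0,b]}|P| \leq 2\max\{|P(0)|, |P(1)|, \ldots, |P(b)|\}.
\end{equation}
This observation is due to Ehlich and Zeller \cite{EZ}.

\begin{lemma}\label{l.Markov}
Let $\ell, D, M$ be positive integers and put $N:=4D^2M$. Let $Q$ be a real polynomial of degree at most $D$ with $Q(0)=1$ and $Q(1)=0$. Suppose that $|Q(m)| \leq 2$ for integers $0 \leq m \leq M$, and that $|Q(m)| \leq 2^{\ell}$ for integers $0 \leq m \leq N$. Then $M \leq 12(\ell+2)^2$.
\end{lemma}

\begin{proof}
By (\ref{e.EZ}) and Markov's inequality, $|Q^{(j)}| \leq (2M)^{-j}2^{\ell+1}$ on $[0,N]$ for all $j$. Let $P$ be the Taylor polynomial of $Q$ at $0$ of degree at most $\ell+2$. Then $|Q-P| \leq 1/4$ on $[0,M]$. Suppose $M>12(\ell+2)^2$. By (\ref{e.EZ}) we have $|P| \leq 9/2$ on $[0,M]$, and hence $|P'| \leq 9(\ell+2)^2/M<3/4$ there. This contradicts $P(0)-P(1) \geq 3/4$.
\end{proof}

Put $k := \kappa^{32}$. We write $\lct$ for the log canonical threshold of an ideal sheaf, with $\lct(0)=0$ and $\lct(\sO)=\infty$.

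\begin{proposition}\label{p.ladder}
Let $Y \subset X$ be the scheme-theoretic intersection of $n-\nu$ members of $|L|$, where $k \leq \nu \leq n$. Assume that $Y$ is a normal variety of dimension $\nu$ with canonical singularities. Then $|\sO_Y(1)|$ is not empty, and its general member is a normal variety with canonical singularities.
\end{proposition}

\begin{proof}
By adjunction, $-K_Y \sim \iota_Y L$ with $\iota_Y := \nu+1-c$. Since $R$ is Cohen--Macaulay, the section ring of $Y$ is the quotient of $R$ by the $n-\nu$ equations of $Y$. Its Hilbert series is $h(t)/(1-t)^{\nu+1}$, so Proposition \ref{p.growth} gives
\begin{equation}\label{e.crude}
h^0(\sO_Y(m)) \leq 2^{2\kappa^3}\binom{m+\nu}{m} \qquad \mbox{for } m \geq 0.
\end{equation}
Set
$$M := \kappa^7, \quad D := c+(c+1)M, \quad N:=4D^2M, \quad r := \nu-D.$$
Then $D \leq 2\kappa^8$, $N \leq 16\kappa^{23}$ and $r \geq 2DN$.

Choose a nonsingular point $x \in Y$. Let $\fa \subset \sO_Y$ be the ideal sheaf generated by all sections of $\sO_Y(m)$, $1 \leq m \leq M$, which vanish to order $>m$ at $x$. Let $\fb \subset \sO_Y$ be the base ideal of $|\sO_Y(1)|$. Take a log resolution $\mu: Y' \to Y$ of those of the ideals $\fa$, $\fb$, $\fa+\fb$ which are nonzero. Denote the corresponding divisors on $Y'$ by $G_{\fa}$, $G_{\fb}$, $G$, and write $L$ for $\mu^*L$. The divisors $ML-G_{\fa}$, $L-G_{\fb}$ and $ML-G$ are nef, since their line bundles are quotients of sums of nef line bundles. The divisor $K_{Y'/Y}$ is integral and effective.

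\medskip
{\em Step 1. We have $\lct(\fa) \leq c$.} Take $\Lambda$ from Lemma \ref{l.lines} (i). A line through $x$ which meets $Y$ in a second point lies in $Y$. Thus $\fa$ vanishes on $\Lambda \cap Y$ by Lemma \ref{l.lines} (ii). This set has a component through $x$ of codimension at most $c$ in $Y$. Either $\fa=0$, or blowing up this component gives the bound.

\medskip
{\em Step 2. We have $\lct(\fa+\fb)>c+1$.} Suppose that $\lambda := \lct(\fa+\fb) \leq c+1$. Let
$$\sJ := \mu_*\sO_{Y'}(K_{Y'/Y}-\lfloor \lambda G \rfloor) \subsetneq \sO_Y,$$
or $\sJ:=0$ if $\fa+\fb=0$. It defines a nonempty subscheme $W \subset Y$. The coefficients of $K_{Y'/Y}-\lfloor \lambda G\rfloor$ are at least $-1$, and they are negative only along components of $G$. Hence $\fa+\fb \subset \sJ$.

For $m \geq -r$ we have $m+\iota_Y-\lambda M>0$, so $(m+\iota_Y)L-\lambda G$ is nef and big. By Kawamata--Viehweg vanishing, $\sJ(m)$ and $\sO_Y(m)$ have no higher cohomology. Therefore, for $m \geq -r$, the map $H^0(\sO_Y(m)) \to H^0(\sO_W(m))$ is surjective and $\chi(\sO_W(m))=h^0(\sO_W(m))$. In particular $\chi(\sO_W(m))=0$ for $-r \leq m \leq -1$, and we can write
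$$\chi(\sO_W(m)) = \binom{m+r}{r}Q(m), \qquad \deg Q \leq D.$$
We have $Q(0)=1$ because $W \neq \emptyset$, and $Q(1)=0$ because $\fb \subset \sJ$. Since $\fa \subset \sJ$, the restriction map factors through the $m$-jets at $x$ for $m \leq M$. Thus $h^0(\sO_W(m)) \leq \binom{m+\nu}{m}$ for $0 \leq m \leq M$. Moreover
$$\binom{m+\nu}{m}\Big/\binom{m+r}{m} \leq (\nu/r)^m \leq \exp(DN/r) \leq 2 \qquad \mbox{for } 0 \leq m \leq N.$$
Together with (\ref{e.crude}), this shows that Lemma \ref{l.Markov} applies with $\ell=2\kappa^3+1$. It gives $\kappa^7 \leq 12(2\kappa^3+3)^2$, which is false for $\kappa \geq 100$.

\medskip
{\em Step 3. We have $\lct(\fb)>1$.} Suppose not. By Steps 1 and 2, both $\fa$ and $\fb$ are nonzero. We use the connectedness argument of Koll\'ar and Shokurov. Write
$$cG_{\fa}+G_{\fb}-K_{Y'/Y} = \Delta^+ - \Delta^-,$$
where $\Delta^{\pm}$ are effective without common components. The divisor $\Delta^-$ is exceptional, and
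$$\Delta^- -\Delta^+ - K_{Y'} \sim (\iota_Y-cM-1)L + c(ML-G_{\fa})+(L-G_{\fb})$$
is nef and big. So $\C = H^0(\sO_{Y'}(\Delta^-))$ surjects onto $H^0(\sO_{\Delta^+}(\Delta^-))$, which contains $H^0(\sO_{\Delta^+})$. Hence $\Delta^+$ is connected.

Let $a_E, b_E, k_E$ be the coefficients of a prime divisor $E$ in $G_{\fa}, G_{\fb}, K_{Y'/Y}$. By Step 2, every component $E$ of $\Delta^+$ satisfies
$$ca_E+b_E \geq k_E+1>(c+1)\min(a_E,b_E),$$
so $a_E \neq b_E$. By Step 1, some component has $ca_E \geq k_E+1$, and then $a_E>b_E$. By our supposition, some component has $b_E \geq k_E+1$, and then $b_E>a_E$. But a divisor with $a_E>b_E$ cannot meet one with $b_E>a_E$. Indeed $(\fa+\fb)\sO_{Y'}$ is invertible, so at each point one of the local equations of $G_{\fa}$ and $G_{\fb}$ divides the other. This contradicts the connectedness of $\Delta^+$.

\medskip
{\em Step 4.} By Step 3, we have $\fb \neq 0$ and $K_{Y'/Y}-G_{\fb} \geq 0$. For a general $Z \in |\sO_Y(1)|$, write $\mu^*Z=Z'+G_{\fb}$. By Bertini's theorem, $Z'$ is nonsingular and has normal crossings with the exceptional divisors. We have
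$$K_{Y'}+Z' = \mu^*(K_Y+Z)+(K_{Y'/Y}-G_{\fb}).$$
Thus $(Y,Z)$ is plt and $Z$ is normal (\cite{KM}, Proposition 5.51). It is connected, being ample. Restricting the formula to $Z'$ shows that $Z$ has canonical singularities.
\end{proof}

Put $d := 4k^3 = 4\kappa^{96}$ and $s := \kappa^{34}$.

\begin{proposition}\label{p.presentation}
We can write $R=S/I$ for a positively graded polynomial ring $S$ in such a way that
\begin{itemize}
\item[(i)] the variables of $S$ have degree at most $d$, and $I$ is generated in degrees at most $d$;
\item[(ii)] there are variables $z_1, \ldots, z_{n-k}$ of degree $1$ whose differentials span a subspace of codimension at most $s$ in $T^*_uU$, for every $u \in U$.
\end{itemize}
\end{proposition}

\begin{proof}
Repeated use of Proposition \ref{p.ladder} gives $z_1, \ldots, z_{n-k} \in R_1$ which cut out a $k$-dimensional variety $Y$ with canonical singularities. We use Koll\'ar's form of the Angehrn--Siu theorem (\cite{Ko2}, Theorem 5.8). It implies that on a projective klt variety of dimension $k$, a Cartier divisor $K_Y+aL$ is base point free if $L$ is ample Cartier and $a>k(k+1)/2$. Thus $\sO_Y(k^2)$ is globally generated. Choose $k+1$ elements of $R_{k^2}$ without common zero on $Y$. Together with the $z_j$, they form a homogeneous system of parameters of $R$.

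The Cohen--Macaulay ring $R$ is a free module over the polynomial ring $S_0$ on these parameters. The generating function of the degrees of a homogeneous basis $y_0=1, y_1, \ldots, y_{\rho-1}$ is
$$h(t)(1+t+\cdots+t^{k^2-1})^{k+1}.$$
Hence $1 \leq \deg y_j \leq 2k^3$ for $j \geq 1$, and $\rho \leq 2^{2\kappa^3}k^{2(k+1)}$. Let $S$ be the polynomial ring over $S_0$ on variables $y_1, \ldots, y_{\rho-1}$. The ideal $I$ is generated by the relations expressing the products $y_iy_j$ in the basis. This proves (i).

Suppose that the differential of the finite flat morphism $\Spec R \to \Spec S_0$ has corank $\sigma$ at $u \in U$. The fiber is defined near $u$ by $\sigma$ equations of order at least $2$ in $\sigma$ variables. Its length is therefore at least $2^{\sigma}$, so $2^{\sigma} \leq \rho$. The codimension in (ii) is at most $\log_2\rho+k+1 \leq s$.
\end{proof}

\section{Hilbert series of tensor bundles}

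Fix a presentation as in Proposition \ref{p.presentation} and let $a_j$ be the degrees of the variables of $S$. The conormal sequence of $U \subset \Spec S \setminus \{0\}$ descends to an exact sequence of vector bundles
\begin{equation}\label{e.conormal}
0 \to \sC \to \sF := \oplus_j \sO(-a_j) \to \sP \to 0.
\end{equation}
Put $\sN := \sC^*$. The generators of $I$ generate $\sC$, so
\begin{equation}\label{e.normal}
\sN \mbox{ is a subbundle of a sum of line bundles } \sO(a) \mbox{ with } a \leq d.
\end{equation}
The rank of $\sN$ may be far larger than $n$, but it will not enter any estimate. Put $e:=\kappa^{131}$, so that $e \geq c+d(s+2)$.

\begin{lemma}\label{l.Nakano}
The bundles $\sP(e)$ and $\sN(e)$ carry Nakano semipositive metrics. Consequently
$$H^q(\sP^{\otimes a} \otimes \sN^{\otimes b}(m))=0 \qquad \mbox{for } q>0 \mbox{ and } m>(a+b)e-\iota.$$
\end{lemma}

\begin{proof}
Give $\sO(1)$ a metric with positive curvature form $\omega$. Write $\sF^*=\sF_1 \oplus \sF_2$, where $\sF_1=\sO(1)^{n-k}$ corresponds to the variables $z_j$. Give $\sF^*$ the direct sum metric, multiplied on $\sF_2$ by a small constant $\varepsilon>0$. Its curvature is $\omega \otimes {\rm diag}(a_j)$ for every $\varepsilon$. By the Gauss--Codazzi formulas for $0 \to \sP^* \to \sF^* \to \sN \to 0$, the induced metrics have curvatures
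$$\Theta(\sP^*)=\omega \otimes A-B, \qquad \Theta(\sN) = \omega \otimes A'+B'.$$
Here $A$ and $A'$ are the compressions of ${\rm diag}(a_j)$ to $\sP^*$ and to its orthogonal complement, so their eigenvalues lie in $[1,d]$. The terms $B$ and $B'$ are Griffiths semipositive and have the same trace, a $(1,1)$-form $\beta$.

Let $\Pi$ be the compression to $\sP^*$ of the orthogonal projection onto $\sF_2$. Then $0 \leq \Pi \leq 1$ and $A \leq 1+(d-1)\Pi$. The map $\sP^* \to \sF_1$, $v \mapsto v_1$, has rank at least $n+1-s$ everywhere, by Proposition \ref{p.presentation} (ii). By compactness, there is $\delta>0$ such that every fiber of $\sP^*$ has a subspace of codimension $s$ on which $|v_1| \geq \delta|v|$ in the metric with $\varepsilon=1$. On this subspace, $\langle \Pi v,v \rangle \leq \varepsilon\delta^{-2}|v|^2$ in the metric with parameter $\varepsilon$. For small $\varepsilon$ we thus have $\tr \Pi \leq s+1$, and
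$$\tr A \leq n+1+(d-1)(s+1).$$
The line bundle $\det\sP=\sO(c-n-1)$ has curvature $\beta-(\tr A)\omega$. It follows that $\sO(e)$ has a metric with curvature at least $\beta+d\omega$.

The theorem of Demailly and Skoda (\cite{De}, VII.8.2) is the pointwise statement that $\Theta+(\tr \Theta) \otimes {\rm Id}$ is Nakano semipositive whenever $\Theta$ is Griffiths semipositive. Apply it to the transpose $B^t$ and to $B'$. Since $\Theta(\sP)=-\omega \otimes A^t+B^t$, we see that $\sP(e)$ and $\sN(e)$ are Nakano semipositive. Tensor products of Nakano semipositive bundles are Nakano semipositive, so the last assertion follows from Nakano's vanishing theorem.
\end{proof}

\begin{definition}\label{d.series}
For a vector bundle $E$ on $X$, define the Laurent series
$$H_E := \sum_{m \in \Z} h^0(E(m))\,t^m, \qquad \hs{E} := H_E/H.$$
We write $[\,\cdot\,]_m$ for the coefficient of $t^m$. Put $\tau := (c+1)d$. We say that $E$ is {\em admissible} if it is a direct summand of $\sP^{\otimes a}$ or of $\sP^{\otimes a} \otimes \sN$ for some $0 \leq a \leq 2\tau+1$.
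\end{definition}

By Lemma \ref{l.slope} and (\ref{e.normal}), the series $H_E$ and $\hs{E}$ have order at least $-d$ when $E$ is admissible.

\begin{proposition}\label{p.mult}
If $E$, $E'$ and $E \otimes E'$ are admissible, then $\hs{E \otimes E'} = \hs{E}\hs{E'}$.
\end{proposition}

\begin{proof}
Put $w:=(2\tau+2)e$ and $J := 2(w+c+d)$. We have $\tau \leq 5\kappa^{97}$ and $J \leq \kappa^{229}$, so $Je \leq \kappa^{360}<\iota$.

For $1 \leq j \leq J$, Lemma \ref{l.Nakano} gives $H^j(\wedge^j\sP)=0$. From (\ref{e.Euler}) we have the exact sequence
$$0 \to \Omega^j_X \to \wedge^j\sP \to \Omega_X^{j-1} \to 0.$$
So $H^{j-1}(\Omega_X^{j-1}) \to H^j(\Omega_X^j)$ is surjective, and $H^{j,j}(X)$ is spanned by $L^j$ for all $j \leq J$. Hence there is a polynomial $\varphi_E=\sum_l \varphi_l t^l \in \Q[t]$ such that ${\rm ch}(E)$ and $\sum_l \varphi_l\,{\rm ch}(\sO(-l))$ agree up to codimension $J$. Choose $\varphi_{E'}$ in the same way. We may take $\varphi_{E \otimes E'}=\varphi_E\varphi_{E'}$.

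By Lemma \ref{l.Nakano}, we have $h^0(E(m))=\chi(E(m))$ for $m \geq w+c-n$. Thus $h_E := (1-t)^{n+1}H_E$ is a Laurent polynomial with exponents in $[-d,w+c]$. By Riemann--Roch, the polynomial $\chi(E(m))-\sum_l\varphi_l\,\chi(\sO(m-l))$ has degree less than $n-J$. Therefore $H_E-\varphi_EH$ has a pole of order at most $n-J$ at $t=1$, that is,
$$h_E \equiv \varphi_E\, h \mod (1-t)^{J+1}.$$
The same statements hold for $E'$ and $E \otimes E'$. It follows that $h\,h_{E \otimes E'}-h_Eh_{E'}$ is divisible by $(1-t)^{J+1}$. Its exponents lie in the interval $[-2d,2w+2c]$ of length $J$, so it is zero.
\end{proof}

\begin{proposition}\label{p.sym}
We have $\sum_{j=0}^{\tau}\hs{\Sym^j\sP} \equiv H \mod t^{d+1}$.
\end{proposition}

\begin{proof}
The elements of $H^0((\wedge^j\sP)(m))$ are the homogeneous $j$-forms of degree $m$ on $U$. Contraction with the Euler vector field makes these spaces into a complex, which is exact for $m \neq 0$ by Cartan's homotopy formula. For $m=0$ only the constants occur, by Lemma \ref{l.slope}. Hence
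$$H \cdot \sum_j (-1)^j\hs{\wedge^j\sP}=1.$$
For $1 \leq l \leq \tau$, the Koszul complex with terms $\wedge^j\sP \otimes \Sym^{l-j}\sP$ is split exact. By Proposition \ref{p.mult},
$$\sum_{j=0}^{l}(-1)^j\hs{\wedge^j\sP}\hs{\Sym^{l-j}\sP}=0.$$
For $l>\tau$, every term on the left has order at least $l/(c+1)>d$ by Lemma \ref{l.slope}. So $\sum_{j \leq \tau}\hs{\Sym^j\sP}$ is also an inverse of $\sum_j(-1)^j\hs{\wedge^j\sP}$ modulo $t^{d+1}$.
\end{proof}

\section{Weighted complete intersections}

We now take fundamental forms along the diagonal of $U \times U$ rather than at a point.

\begin{definition}\label{d.diagonal}
Let $E,E'$ be vector bundles on $X$ and let $m \in \Z$. Regard
$$V := \oplus_{a \in \Z} H^0(E(a)) \otimes H^0(E'(m-a))$$
as a space of sections of $E \boxtimes E'$ on $U \times U$. It has dimension $[H_EH_{E'}]_m$. Let $V^j \subset V$ consist of the sections vanishing to order at least $j$ along the diagonal. Taking leading terms gives injections
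$$V^j/V^{j+1} \to H^0(\Sym^j\sP \otimes E \otimes E'(m)).$$
We say that the pair $(E,E')$ is {\em full in degree} $m$ if all these maps are bijective. This is equivalent to
\begin{equation}\label{e.full}
\sum_{j \geq 0} h^0(\Sym^j\sP \otimes E \otimes E'(m)) = [H_EH_{E'}]_m.
\end{equation}
\end{definition}

\begin{proposition}\label{p.split}
We have $\sC \simeq \oplus_j\sO(-d_j)$ with $1 \leq d_j \leq d$.
\end{proposition}

\begin{proof}
We verify (\ref{e.full}) three times. In each case the terms with $j>\tau$ vanish, by Lemma \ref{l.slope}, (\ref{e.conormal}) and (\ref{e.normal}). Put $\gamma := \sum_j t^{a_j}-\hs{\sP}$, a power series in $t$.

First, $(\sO,\sO)$ is full in every degree $m \leq d$ by Proposition \ref{p.sym}. The case $j=1$ says that every section of $\sP(m)$ is a sum of forms $f\,dg$ with $f,g \in R$. Thus
\begin{equation}\label{e.onto}
H^0(\sF(m)) \to H^0(\sP(m)) \mbox{ is surjective for } m \leq d,
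\end{equation}
and therefore $H_{\sC} \equiv \gamma H \mod t^{d+1}$.

Second, let $G_l := \sN \otimes \Sym^l\sP$ with $0 \leq l \leq \tau$. The series $\hs{\sP}\hs{G_l}$ has order at least $-d$. So Propositions \ref{p.mult} and \ref{p.sym} give
$$\sum_{j \leq \tau}h^0(\Sym^j\sP \otimes \sP \otimes G_l) = \Big[H\hs{\sP}\hs{G_l}\sum_{j \leq \tau}\hs{\Sym^j\sP}\Big]_0 = [H_{\sP}H_{G_l}]_0.$$
Hence $(\sP,G_l)$ is full in degree $0$. In particular, $H^0(\sP \otimes G_l)$ is spanned by products of sections of $\sP(a)$ and $G_l(-a)$, where necessarily $a \leq d$. By (\ref{e.onto}), the map $H^0(\sF \otimes G_l) \to H^0(\sP \otimes G_l)$ is surjective. Its kernel therefore has dimension
$$h^0(\sC \otimes G_l) = [\gamma H_{G_l}]_0 = [\gamma H_{\sN}\hs{\Sym^l\sP}]_0.$$

Third, sum the last formula over $l$. Since $H_{\sN}$ has order at least $-d$, Proposition \ref{p.sym} yields
$$\sum_{l \leq \tau}h^0(\Sym^l\sP \otimes \sC \otimes \sN) = [\gamma H H_{\sN}]_0 = [H_{\sC}H_{\sN}]_0.$$
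So $(\sC,\sN)$ is full in degree $0$. In particular, the identity ${\rm Id}_{\sC} \in H^0(\sC \otimes \sN)$ is a sum of products of sections of $\sC(a)$ and $\sN(-a)$. In other words, it factors through a direct sum of line bundles. By the Krull--Schmidt theorem, $\sC$ is a direct sum of line bundles. The bounds on the $d_j$ follow from (\ref{e.conormal}) and (\ref{e.normal}).
\end{proof}

\begin{theorem}\label{t.main}
Let $X$ be a Fano manifold of dimension $n$ and coindex $c$. If $n \geq \max(c,10^4)^{400}$, then $X$ is a weighted complete intersection.
\end{theorem}

\begin{proof}
We may assume $c \geq 1$. The integer $\kappa := \lceil n^{1/400} \rceil \geq \max(c,10^4)$ satisfies (\ref{e.kappa}), so the preceding results apply.

For $l \leq \tau$, the sequence (\ref{e.conormal}) gives a resolution of $\Sym^l\sP$ with terms $\wedge^j\sC \otimes \Sym^{l-j}\sF$. Its length is at most $l<n$. By Proposition \ref{p.split}, its terms are sums of line bundles, which have no intermediate cohomology. So it remains exact on global sections after any twist. Summing over $l$ and using Proposition \ref{p.sym}, we get
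$$H \equiv \sum_{l \leq \tau}\hs{\Sym^l\sP} \equiv \frac{\prod_j(1-t^{d_j})}{\prod_j(1-t^{a_j})} \mod t^{d+1}.$$
Dividing by $\prod_j(1-t^{d_j})$ gives
\begin{equation}\label{e.count}
\sum_{l \geq 0}h^0((\Sym^l\sC)(m)) = \dim S_m \qquad \mbox{for } m \leq d.
\end{equation}

Filter $S_m$ by the order of vanishing along $U \subset \Spec S$. The $l$-th graded piece injects into $H^0((\Sym^l\sC)(m))$. By (\ref{e.count}), these injections are bijective for $m \leq d$. Taking $l=1$ and $m=d_j$, we find $f_j \in I_{d_j}$ whose differential generates the $j$-th summand of $\sC$.

Every section of $(\Sym^l\sC)(m)$ is a form of degree $l$ in the $df_j$ with coefficients in $R$. Thus we can raise the order of vanishing of any homogeneous element of $I$ by subtracting an element of the ideal $(f_j)$ of the same degree. As $S_m$ is finite-dimensional, the process ends at zero. Hence the $f_j$ generate $I$. Their number is the rank of $\sC$, which is the height of $I$, so they form a regular sequence.
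\end{proof}

Smooth Fano weighted complete intersections are well understood; see \cite{Ov}, \cite{PST} and \cite{PS}. We record the consequence for the varieties studied in \cite{FH}.

\begin{corollary}\label{c.Euler}
For $X$ as in Theorem \ref{t.main}, the following are equivalent.
\begin{itemize}
\item[(i)] $X$ is Euler-symmetric under some projective embedding.
\item[(ii)] $X$ is an equivariant compactification of $\mathbb{G}_a^n$.
\item[(iii)] ${\rm Aut}(X)$ is infinite.
\item[(iv)] $X$ is a projective space or a hyperquadric.
\end{itemize}
\end{corollary}

\begin{proof}
The implications (iv) $\Rightarrow$ (i) $\Rightarrow$ (ii) are Example 3.13 and Theorem 3.7 of \cite{FH}, and (ii) $\Rightarrow$ (iii) is clear. Assume (iii) and $c \geq 1$. The weighted projective space ${\rm Proj}\,S$ is well formed, because at least two of its weights equal $1$. Since $\C^{\times}$ acts freely on $U$, the subvariety $X$ avoids its singular locus and is well formed too. By Theorem 1.3 of \cite{PS}, a smooth well formed weighted complete intersection of dimension at least $3$ has finite automorphism group, unless it is a projective space or a hyperquadric. This gives (iv).
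\end{proof}

Example \ref{e.range} only excludes bounds with $n \leq 2c+2$. Our method does not reach a linear bound, but we expect one to hold.

\begin{conjecture}
There is a constant $C$ such that every Fano manifold of coindex $c$ and dimension greater than $Cc$ is a weighted complete intersection.
\end{conjecture}

\begin{thebibliography}{BEL}
\bibitem[Am]{Am} F. Ambro, Ladders on Fano varieties, arXiv:alg-geom/9710005.
\bibitem[BEL]{BEL} A. Bertram, L. Ein and R. Lazarsfeld, Vanishing theorems, a theorem of Severi, and the equations defining projective varieties, J. Amer. Math. Soc. 4 (1991).
\bibitem[BV]{BV} W. Barth and A. Van de Ven, A decomposability criterion for algebraic 2-bundles on projective spaces, Invent. Math. 25 (1974).
\bibitem[D]{D} On projective varieties of degree less than their dimension, preprint, arXiv:2612.15357.
\bibitem[De]{De} J.-P. Demailly, Complex analytic and differential geometry, online book, 2012.
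\bibitem[EZ]{EZ} H. Ehlich and K. Zeller, Schwankung von Polynomen zwischen Gitterpunkten, Math. Z. 86 (1964).
\bibitem[FH]{FH} B. Fu and J.-M. Hwang, Euler-symmetric projective varieties, arXiv:1707.06764.
\bibitem[Fj]{Fj} T. Fujita, Classification theories of polarized varieties, Cambridge Univ. Press, 1990.
\bibitem[Fl]{Fl} E. Floris, Fundamental divisors on Fano varieties of index $n-3$, arXiv:1009.0812.
\bibitem[FM]{FM} B. Fu and P. Montero, Equivariant compactifications of vector groups with high index, C. R. Math. Acad. Sci. Paris 357 (2019).
\bibitem[HL]{HL} D. Huybrechts and M. Lehn, The geometry of moduli spaces of sheaves, 2nd ed., Cambridge Univ. Press, 2010.
\bibitem[IR]{IR} P. Ionescu and F. Russo, Manifolds covered by lines and the Hartshorne Conjecture for quadratic manifolds, arXiv:1209.2047.
\bibitem[KM]{KM} J. Koll\'ar and S. Mori, Birational geometry of algebraic varieties, Cambridge Univ. Press, 1998.
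\bibitem[KO]{KO} S. Kobayashi and T. Ochiai, Characterizations of complex projective spaces and hyperquadrics, J. Math. Kyoto Univ. 13 (1973).
\bibitem[Ko1]{Ko} J. Koll\'ar, Rational curves on algebraic varieties, Springer, 1996.
\bibitem[Ko2]{Ko2} J. Koll\'ar, Singularities of pairs, Proc. Sympos. Pure Math. 62, Part 1 (1997).
\bibitem[Li]{Li} J. Liu, Second Chern class of Fano manifolds and anti-canonical geometry, Math. Ann. 375 (2019).
\bibitem[LZ]{LZ} K. Lyu and K. Zhang, Quantized volume comparison for Fano manifolds, II, arXiv:2608.17397.
\bibitem[Me]{Me} M. Mella, Existence of good divisors on Mukai varieties, arXiv:alg-geom/9705012.
\bibitem[Mu]{Mu} S. Mukai, Biregular classification of Fano 3-folds and Fano manifolds of coindex 3, Proc. Nat. Acad. Sci. USA 86 (1989).
\bibitem[Ov]{Ov} M. Ovcharenko, The classification of smooth well-formed Fano weighted complete intersections, arXiv:2006.05666.
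\bibitem[PS]{PS} V. Przyjalkowski and C. Shramov, Automorphisms of weighted complete intersections, arXiv:1905.12574.
\bibitem[PST]{PST} M. Pizzato, T. Sano and L. Tasin, Effective non-vanishing for Fano weighted complete intersections, arXiv:1703.07344.
\bibitem[Ra]{Ra} Z. Ran, On semipositivity of sheaves of differential operators and the degree of a unipolar $\Q$-Fano variety, Bull. London Math. Soc. 34 (2002).
\bibitem[Wi]{Wi} J. Wi\'sniewski, On a conjecture of Mukai, Manuscripta Math. 68 (1990).
\end{thebibliography}

\end{document}
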